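\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wg}{Wg}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}

\title{Non-Convex Rank Regularization and\\ Matrix Completion at the Information Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
This paper is about recovering a low rank matrix from a random subset of its entries. An $n\times N$ matrix of rank $r$ has $r(n+N-r)$ degrees of freedom, and in general it cannot be recovered from fewer entries. Non-convex methods are observed to work close to this limit, but the published guarantees lose both constants and logarithmic factors.

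We prove that the limit is attained in polynomial time. Suppose that a fixed fraction of the entries is observed, and that the matrix has random singular vectors and bounded condition number. If the number of observations exceeds the degrees of freedom by any fixed factor larger than one, then with high probability an explicit non-convex iteration converges linearly to the matrix. It starts from zero, does not know the rank, and uses at most two singular value decompositions per step.
\end{abstract}

\section{Introduction}
Low rank models are a standard way of filling in missing data. If the entries of an $n\times N$ matrix $X$, $n\le N$, are known on a set $\Omega$, one would like to minimize
\begin{equation}\label{eq:rank}
\mu\rank(M)+\|P_\Omega(M-X)\|_F^2,
\end{equation}
where $P_\Omega$ sets the entries outside $\Omega$ to zero. The usual approach replaces the rank with the nuclear norm. For random $\Omega$ this recovers an incoherent matrix of rank $r$ from a number of entries of order $Nr$ times logarithmic factors \cite{cr,ct,dc}. The iterative method of \cite{kelner} needs $Nr^{1+o(1)}$ entries, up to logarithms, when the singular vectors are random. None of these bounds applies when $r$ is proportional to $N$. The nuclear norm also pays for its shrinking bias. Even with Gaussian measurements it needs up to three times the number of degrees of freedom
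\[
d=r(n+N-r),
\]
see \cite{dgm,dg}.

Olsson et al.\ \cite{olsson} replace the rank term in \eqref{eq:rank} with the unbiased penalty
\begin{equation}\label{eq:rmu}
r_\mu(\sigma(M))=\sum_i\big(\mu-\max(\sqrt\mu-\sigma_i(M),0)^2\big).
\end{equation}
Under a restricted isometry property (RIP) they give conditions for the stationary points to be far apart, so that a well initialized local method can be expected to succeed. They do not say how to initialize, or how much data the removal of bias can save. Their theory also excludes missing data, since $P_\Omega$ annihilates matrices of rank one. Experiments suggest a striking answer: non-convex methods complete random matrices from little more than $d$ entries \cite{tw,ks,bnz}. We know of no published proof that any efficient method does so.

In this paper we give such a proof. We use the random orthogonal model of \cite{cr}, in which the singular vectors of $X$ are uniformly distributed. Fix $0<\eps<p<1$ and $\kappa\ge1$. Let $n\ge\eps N$, let the non-zero singular values of $X$ be arbitrary numbers in $[1/\kappa,\kappa]$, and observe each entry independently with probability $p$. Our main result, Theorem~\ref{thm:main}, states that if
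\begin{equation}\label{eq:count}
r(n+N-r)\le(p-\eps)\,nN,
\end{equation}
then with probability tending to one our iterates satisfy
\[
\|M_j-X\|_F\le\sqrt n\,(1-\eps^3/128)^j\qquad\text{for all }j.
\]
No method can do this if $p-\eps$ is replaced by $p+\eps$. At every fixed sampling rate, efficient completion is therefore possible up to the rank given by parameter counting. This threshold does not depend on $\kappa$.

The method first takes a bounded number of steps with a non-convex penalty on the \emph{gaps} between singular values. This brings it to a region where \eqref{eq:rmu} can be minimized by hard thresholding. The main difficulty is that every step must reuse almost all of the data, so the iterates depend on $\Omega$. We show that for the right step length the effects of this dependence cancel.

Several ingredients come from earlier work. Romanov and Gavish \cite{rg} found empirically that message passing with non-convex shrinkage comes close to $d$ for dense random measurements. For such measurements state evolution is proved in \cite{bmn} and the Bayes error is computed in \cite{xu}. Our shrinkage is a version of the rotationally invariant estimator of \cite{bun,troiani}, and Section~\ref{sec:reg} is a smoothed, rectangular form of Voiculescu's free Cram\'er--Rao inequality \cite{voi}. The step length is the divergence-free choice of \cite{maping}, which was applied to low rank recovery in \cite{tarm}. Moment expansions of message passing appear in \cite{blm,wzf}, and the role of cactus graphs is known from \cite{cdm,wzf}. Limit laws for products of projections, related to Section~\ref{sec:tangent}, are studied in \cite{kunisky}.

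\section{Notation and Preliminaries}\label{sec:prelim}
We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{\max}$ for the operator norm, the Frobenius norm and the largest absolute entry. Element wise multiplication is denoted $\odot$.

Throughout, $X=UDV^T$, where $U$ and $V$ are independent Haar distributed orthogonal matrices and $D$ is a fixed $n\times N$ diagonal matrix with $r$ non-zero entries, all in $[1/\kappa,\kappa]$. The set $\Omega$ is independent of $X$. We assume $\eps N\le n\le N$ and \eqref{eq:count}, which implies $r<n$. We put
\[
\beta=n/N,\qquad \rho=d/(nN)\le p-\eps,\qquad \rho_1=p-3\eps/4 .
\]
An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$, uniformly in $n$, $r$ and $D$. Constants $C,c>0$ do not depend on $N$, $n$, $r$ or $D$.

For an $n\times N$ matrix $Y$, let $\nu_Y$ be the uniform probability measure on the $2n$ numbers $\pm\sigma_i(Y)$. An odd function $g$ acts on $Y$ through its singular values. By \cite{acp} and Mirsky's inequality,
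\begin{equation}\label{eq:lip}
\|g(Y)-g(Y')\|_F\le\operatorname{Lip}(g)\|Y-Y'\|_F,\qquad
\mathcal W_2(\nu_Y,\nu_{Y'})\le\|Y-Y'\|_F/\sqrt n,
\end{equation}
where $\mathcal W_2$ is the Wasserstein distance. We write $g[x,y]=(g(x)-g(y))/(x-y)$, with $g[x,x]=g'(x)$. For a symmetric probability measure $\nu$ we define
\[
\alpha(\nu,g)=\beta\iint g[x,y]\,d\nu(x)\,d\nu(y)+(1-\beta)\int g[x,0]\,d\nu(x).
\]
This can be thought of as the average slope of the matrix map $Y\mapsto g(Y)$.

By compactness it suffices to prove asymptotic statements along sequences for which $\beta$, $r/N$ and $\nu_X$ converge. We fix such a sequence, and in limiting formulas $\beta$ and $\rho$ stand for their limits. Let $G$ be independent of $X$ with independent $\mathcal N(0,1/N)$ entries. Then $\E\nu_{X+\tau G}$ converges, with all moments, to a measure $\nu^\tau$ supported in $[-\kappa-2\tau,\kappa+2\tau]$, see \cite{ds}. By \eqref{eq:lip} it is continuous in $\tau$.

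We use the following standard inequalities.
\begin{itemize}
\item[(I1)] An $L$-Lipschitz function of independent uniform variables on $[0,1]$ deviates from its mean by more than $s$ with probability at most $2e^{-cs^2/L^2}$. For a function of $X$ that is $L$-Lipschitz in the Frobenius norm the bound is $2e^{-cNs^2/L^2}$. The latter is concentration on $SO(n)\times SO(N)$ \cite{meckes}, which gives $X$ the same law because $r<n$.
\item[(I2)] Let $F$ be a function of independent variables, and let $F^{(b)}$ be its value when variable $b$ is resampled. For $q\ge2$ we have $\|F-\E F\|_{L^q}\le C\sqrt q\,\|(\sum_b(F-F^{(b)})^2)^{1/2}\|_{L^q}$ \cite{bblm}.
\item[(I3)] Let an $n\times N$ matrix have independent centered entries bounded by $s_*$, whose variances sum to at most $s^2$ in each row and column. Its operator norm exceeds $Cs+x$ with probability at most $CNe^{-cx^2/s_*^2}$ \cite{bvh}.
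\item[(I4)] Let $A_b$ be independent $m\times m$ matrices with $0\preceq A_b\preceq LI$ and $\sum_b\E A_b=sI$. Then $\sum_bA_b\succeq\frac s2I$ except with probability $me^{-s/(8L)}$ \cite{tropp}.
\end{itemize}

\section{Low Rank Regularization}\label{sec:reg}
In this section we introduce the regularizer and bound its effect on a low rank matrix in Gaussian noise. For a width $w>0$ let
\[
h(x)=\frac1{w^2+x^2},\qquad k(x)=xh(x),\qquad f_\nu=k*\big(2\beta\nu+(1-\beta)\delta_0\big).
\]
The matrix $f_{\nu_Y}(Y)$ is the gradient of the non-convex penalty
$\frac1{8N}\sum_{i,j}\log(w^2+(\lambda_i-\lambda_j)^2)$,
where the $\lambda_i$ are the eigenvalues of $\widehat Y=\left[\begin{smallmatrix}0&Y\\Y^T&0\end{smallmatrix}\right]$. We will use the gradient step
\begin{equation}\label{eq:D}
\D(Y)=Y-\frac{f_\nu(Y)}{\max(\alpha(\nu,f_\nu),w)},\qquad\nu=\nu_Y .
\end{equation}
The map $\D$ is Lipschitz in the Frobenius norm, with a constant depending only on $w$. Indeed, $f_\nu$ and its first two derivatives are bounded, so $\|f_\nu(Y)\|_F\le C\sqrt n$. Replacing $\nu$ by $\nu'$ changes $f_\nu$, $f_\nu'$ and $\alpha(\nu,f_\nu)$ by at most $C\mathcal W_2(\nu,\nu')$. The claim now follows from \eqref{eq:lip}.

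The quality of the step is governed by $2\alpha(\nu,f_\nu)-\int f_\nu^2\,d\nu$. The idea is to express this quantity through a convex cubic form in $\nu$, and to bound that form by its tangent at the spectrum of a pure noise matrix of size $(n-r)\times(N-r)$. For finite positive measures let
\[
K(\lambda_1,\lambda_2,\lambda_3)=w^4\iiint h(x-y)h(y-z)h(z-x)\,d\lambda_1(x)\,d\lambda_2(y)\,d\lambda_3(z).
\]

\begin{lemma}\label{lem:cubic}
If $\lambda$ and $m$ are finite positive measures and $f=k*\lambda$, then
\[
\iint f[x,y]\,d\lambda\,d\lambda-\int f^2d\lambda=K(\lambda,\lambda,\lambda)\ge3K(\lambda,m,m)-2K(m,m,m).
\]
\end{lemma}
\begin{proof}
We have $k[s,t]-k(s)k(t)=(w^2-2st)h(s)h(t)$. With $s_1=x-z$, $s_2=z-y$ and $s_3=y-x$, the left hand side is therefore the triple integral of
\[
(w^2+2s_1s_2)(w^2+s_3^2)\,h(s_1)h(s_2)h(s_3).
\]
The sum of the polynomial factor over the three cyclic permutations is
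\[
3w^4+w^2(s_1+s_2+s_3)^2+2s_1s_2s_3(s_1+s_2+s_3)=3w^4,
\]
which proves the equality. The kernel $h$ is positive definite, so $h(x-y)=\langle\phi_x,\phi_y\rangle$ in some Hilbert space. Let $A=\int\phi_x\phi_x^*\,d\lambda$ and $B=\int\phi_x\phi_x^*\,dm$. These operators are positive, and the inequality reads
\[
\tr A^3-3\tr AB^2+2\tr B^3=\tr\big((A-B)^2(A+2B)\big)\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gain}
There is $w_0=w_0(\eps)>0$ such that for all $w\le w_0$, $\beta\in[\eps,1]$, $a\in[0,\beta]$ and $b=a+1-\beta$, and every symmetric probability measure $\nu$,
\[
2\alpha(\nu,f_\nu)-\int f_\nu^2\,d\nu\ \ge\ \int(2a+2b-y^2)_+\,d\nu(y)-\frac{2a^2}\beta-\frac\eps4 .
\]
\end{lemma}
\begin{proof}
Call the left hand side $\Gamma$, and put $\bar\nu=2\beta\nu$ and $\lambda=\bar\nu+(1-\beta)\delta_0$. Since $f_\nu(0)=0$, Lemma~\ref{lem:cubic} gives
\[
2\beta\Gamma=K(\lambda,\lambda,\lambda)-(1-\beta)^2f_\nu'(0),\qquad f_\nu'(0)=\int k'\,d\bar\nu+\frac{1-\beta}{w^2}.
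\]
Expand $K(\lambda,\lambda,\lambda)$ and drop the non-negative terms with exactly one $\delta_0$. The term with three equals $(1-\beta)^3/w^2$ and cancels. For those with two we use $3w^2h(y)^2-k'(y)=(2w^2+y^2)h(y)^2\ge h(y)$. This leaves
\begin{equation}\label{eq:gain1}
2\beta\Gamma\ge K(\bar\nu,\bar\nu,\bar\nu)+(b-a)^2\int h\,d\bar\nu .
\end{equation}

For $\omega\ge0$ let
\[
V_\omega(y)=\Big(2a+2b-y^2-\frac{(b-a)^2}{y^2+\omega^2}\Big)_+ .
\]
Then $V_0(y)=(4a-x^2)_+$ with $x=y-(b-a)/y$. This substitution preserves Lebesgue measure on $\R$, so $\int V_0^{3/2}dy=6\pi a^2$. As $\omega\downarrow0$ the integral $\int V_\omega^{3/2}dy$ decreases to this value. By Dini's theorem the convergence is uniform on $0\le a\le b\le1$. Given $\gamma>0$, fix $\omega>0$ so that the integral is at most $6\pi a^2+\gamma$ for all such $a,b$.

Let $m$ have density $\sqrt{V_\omega}/\pi$. These densities are uniformly bounded, equicontinuous and supported in $[-2,2]$. The kernel $w^4h(s)h(s-t)h(t)$ has total mass $w^4(h*h*h)(0)=\pi^2/3$, and it concentrates at the origin as $w\to0$. Hence, uniformly in $y$, $a$ and $b$,
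\[
3K(\delta_y,m,m)\to V_\omega(y),\qquad K(m,m,m)\to\frac1{3\pi}\int V_\omega^{3/2}dy .
\]
For small $w$ the inequality in Lemma~\ref{lem:cubic} thus gives $K(\bar\nu,\bar\nu,\bar\nu)\ge\int V_\omega\,d\bar\nu-4a^2-\gamma$. If also $w\le\omega$, then $V_\omega(y)+(b-a)^2h(y)\ge(2a+2b-y^2)_+$. Insert these bounds in \eqref{eq:gain1} and take $\gamma=\eps^2/2$.
\end{proof}

\begin{corollary}\label{cor:gain}
Let $\nu=\nu^\tau$, and suppose that $s\ge\tau$ and $w\le w_0s$. Then
\[
\alpha(\nu,f_\nu)\ge\frac{1-\rho_1}{2s^2}\qquad\text{and}\qquad\frac{\int f_\nu^2\,d\nu}{\alpha(\nu,f_\nu)^2}\le\frac{s^2}{1-\rho_1}.
\]
\end{corollary}
\begin{proof}
Write $\alpha=\alpha(\nu,f_\nu)$ and $F=\int f_\nu^2d\nu$. Since $\alpha^2\ge F(2\alpha-F)$, both claims follow from $2\alpha-F\ge(1-\rho_1)/s^2$. Dividing $X$, $\tau$ and $w$ by $s$ multiplies $\alpha$ and $F$ by $s^2$, so we may assume $s=1$.

Rotate so that only the first $r$ rows of $X$ are non-zero, and let $Y=X+\tau G$. Let $\Pi$ be the projection onto the orthogonal complement of the first $r$ rows of $Y$. It has rank $N-r$ and is independent of the other rows. Since $Y-Y\Pi$ has rank at most $r$,
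\[
\E\sum_{i>r}\sigma_i(Y)^2\le\E\|Y\Pi\|_F^2\le(n-r)(N-r)/N .
\]
Let $a$ and $b$ be the limits of $(n-r)/N$ and $(N-r)/N$. Keeping only the singular values with $i>r$, we get $\int(2a+2b-y^2)_+d\nu\ge(2a^2+ab)/\beta$. Lemma~\ref{lem:gain} now gives $2\alpha-F\ge ab/\beta-\eps/4=1-\rho-\eps/4\ge1-\rho_1$.
\end{proof}

\section{Missing Data}\label{sec:missing}
Next we apply the step \eqref{eq:D} to the completion problem. We first set aside a small part of the data. Let $p_1=p-\eps/4$ and define $p_2\ge\eps/4$ by $(1-p_1)(1-p_2)=1-p$. Let $u_{ij}$ be independent and uniform on $[0,1]$, put $\Omega_1=\{(i,j):u_{ij}\le p_1\}$, and let $\Omega_2$ be an independent set sampled at rate $p_2$. We may assume that $\Omega=\Omega_1\cup\Omega_2$, because the algorithm can draw $(u,\Omega_2)$, entry by entry, from its conditional law given $\Omega$.

Fix a Lipschitz function $\psi$ on $[0,1]$ that vanishes on $[p_1,1]$ and has $\int\psi=1$ and $\int\psi^2\le1/(p-\eps/2)$. A slight smoothing of $\mathbf 1_{[0,p_1]}/p_1$ will do. The matrix $W$ with entries $W_{ij}=1-\psi(u_{ij})$ has independent, bounded and centered entries. Their variance $v=\int\psi^2-1$ satisfies
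\begin{equation}\label{eq:theta}
\theta:=\frac{v\rho_1}{1-\rho_1}<1,
\end{equation}
since $\rho_1<p-\eps/2$. Starting from $X_0=0$ we iterate
\begin{equation}\label{eq:stage1}
Y_t=X_t+\psi(u)\odot(X-X_t),\qquad X_{t+1}=\D(Y_t),
\end{equation}
where $\psi$ is applied entry by entry. Only entries of $X$ in $\Omega_1$ are used, and $Y_t=X+W\odot(X_t-X)$.

\begin{lemma}\label{lem:conc}
Fix $w$ and $t$. The entries of $X_t-X$ have mean zero. Any function of $X_t-X$ or of $Y_t$ that is $1$-Lipschitz in the Frobenius norm deviates from its mean by more than $s$ with probability at most $4e^{-cNs^2}$.
\end{lemma}
\begin{proof}
For fixed $u$ the iterates are Lipschitz functions of $X$, so (I1) gives concentration around the conditional mean $\E_X$. Changing the sign of a row of $X$ changes the sign of that row in all iterates. Hence $\E_X(X_t-X)_{ij}=0$, and concentration gives $\E_X(X_t-X)_{ij}^2\le C/N$.

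Let primes denote the run with $u'$ in place of $u$. Then $Y_t-Y_t'=(W-W')\odot(X_t-X)+W'\odot(X_t-X_t')$. By induction,
\[
\E_X\|Y_t-Y_t'\|_F+\E_X\|X_t-X_t'\|_F\le C\|u-u'\|_F/\sqrt N .
\]
The conditional mean is therefore $C/\sqrt N$-Lipschitz in $u$, and (I1) applies again.
\end{proof}

\subsection{Polynomial iterations}
Our goal is to show that $W\odot(X_t-X)$ affects the spectrum like independent Gaussian noise, although $X_t$ depends on $W$. We do this first for polynomial steps, where traces can be expanded.

Consider a cycle with $2\ell$ edges, whose vertices are alternately \emph{row} and \emph{column} vertices, and with one vertex chosen as base. An assignment of indices to the vertices places an entry of $X$ on each edge. Let $\pi$ be a partition of the vertices that does not mix rows and columns. Let $S(\pi)$ be the expected product of the entries, summed over all assignments whose pattern of equal indices is exactly $\pi$. The \emph{weight} of $\pi$ is the limit of $S(\pi)/n$ if the base is a row, and of $S(\pi)/N$ otherwise. We call $\pi$ \emph{crossing} if four vertices in cyclic order alternate between two different blocks.

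Identifying the vertices in each block gives a connected multigraph. It is a cactus, meaning that each edge lies on exactly one simple cycle, precisely when $\pi$ is non-crossing. The next lemma is the real rectangular form of a known formula \cite{cdm,wzf}.

\begin{lemma}\label{lem:cactus}
Crossing partitions have weight zero. There are numbers $\chi_2,\chi_4,\dots$ such that a non-crossing $\pi$ has weight $\beta^j\prod_L\chi_{|L|}$. Here $L$ runs over the cycles of the cactus, and $j$ counts the row blocks that do not contain the base.
\end{lemma}
\begin{proof}
Two pairings $\pp,\qq$ of the $2\ell$ edges together form a number of loops. The difference between $\ell$ and this number is a metric $\dist(\pp,\qq)$. By the Weingarten formula \cite{cs}, the expected product for one assignment is the sum of
\[
C(\pp,\qq)=\sum_{\pp',\qq'}\Wg_n(\pp,\pp')\Wg_N(\qq,\qq')\prod_{\text{loops $L$ of }\pp',\qq'}\ \sum_i\sigma_i(X)^{|L|}
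\]
over all $\pp$ that pair edges with equal row index and all $\qq$ that pair edges with equal column index. Moreover, $n^{\ell+\dist(\pp,\pp')}\Wg_n(\pp,\pp')$ converges to a product over the loops of $\pp,\pp'$ of numbers that depend only on their lengths \cite{cs}.

Let $\pp,\qq$ form $m$ loops. By the triangle inequality $C(\pp,\qq)=O(N^{-\ell-\dist(\pp,\qq)})=O(N^{m-2\ell})$. Only $\pp',\qq'$ lying in order on a geodesic from $\pp$ to $\qq$ contribute at this order. Each step of a geodesic splits a loop, so these pairings are chosen separately inside each loop of $\pp,\qq$. Thus $N^{2\ell-m}C(\pp,\qq)\to\prod_L\chi_{|L|}$, the product being over these loops.

The loops are $m$ edge-disjoint closed trails in the multigraph, whose cycle space has dimension $2\ell-|\pi|+1$. Hence $m\le2\ell-|\pi|+1$, with equality only if the graph is a cactus and the trails are its cycles. The number of assignments is asymptotic to $N^{|\pi|}$ times one factor $\beta$ for each row block. Multiplying gives the claim.
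\end{proof}

Given odd polynomials $q_0,\dots,q_{T-1}$, define
\begin{equation}\label{eq:poly}
\Delta_0=-X,\qquad Z_t=W\odot\Delta_t,\qquad\Delta_{t+1}=Z_t-q_t(X+Z_t),
\end{equation}
and put $\tilde\tau_t^2=v\lim\E\|\Delta_t\|_F^2/n$. The expansion below shows that these limits exist. We call the iteration \emph{admissible} if $\alpha(\nu^{\tilde\tau_t},q_t)=1$ for all $t<T$.

\begin{lemma}\label{lem:poly}
For an admissible iteration, the moments of $\E\nu_{X+Z_t}$ converge to those of $\nu^{\tilde\tau_t}$ for $t\le T$, and
\begin{equation}\label{eq:sepoly}
\tilde\tau_{t+1}^2=v\Big(\int q_t^2\,d\nu^{\tilde\tau_t}-\tilde\tau_t^2\Big)\qquad\text{for }t<T.
\end{equation}
\end{lemma}
\begin{proof}
A \emph{word} is a product of $n\times N$ matrices in which every second factor is transposed. For a square word $A$, let $\varphi(A)$ be the limit of $\E\tr A$ divided by the size of $A$. We put $\varphi(I)=1$ and extend $\varphi$ linearly.

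We use induction on $t$, and assume the claim about moments for all $s<t$. For such $s$, write $\Delta_{s+1}$ as a linear combination of words in $X$ and $Z_s$. Summing, with the coefficients, over all ways of writing one of these words as $AZ_sB$ gives
\begin{equation}\label{eq:cancel}
\sum\varphi(A)\varphi(B)=1-\alpha(\nu^{\tilde\tau_s},q_s)=0 .
\end{equation}
Indeed, for $q(y)=y^{2l+1}$ and $Y=X+Z_s$, the corresponding sum for $q(Y)$ is $\sum_{i+j=l}\varphi((YY^T)^i)\varphi((Y^TY)^j)$. This equals $\alpha(\nu^{\tilde\tau_s},q)$, since the measure is symmetric and $Y^TY$ has $N-n$ additional zero eigenvalues.

Let $W'$ have entries $W_{ij}$, or entries $W_{ij}^2-v$, and put $Z'=W'\odot\Delta_t$. We claim that for $s\le t$ and every $N\times n$ word $M$ in $X$ and $Z_s$,
\begin{equation}\label{eq:sd}
\varphi(Z'M)=\varphi(Z'Z_s^T)\sum_{M=AZ_s^TB}\varphi(A)\varphi(B).
\end{equation}

\emph{Step 1: Expansion.} In the trace of a word, substitute \eqref{eq:poly} until only $X$, $W$ and $W'$ remain. Each resulting monomial is a cycle with entries of $X$ on its edges. Every occurrence of a $Z$, at any depth of the substitution, occupies a path of odd length, which we call an \emph{arc}. It contributes the entry of $W$ or $W'$ indexed by its two end points. The arcs form a forest: the children of an arc are the occurrences of $Z$ in the word substituted for its $\Delta$. Two arcs are either \emph{nested}, one being a descendant of the other, or edge-disjoint.

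A \emph{term} is a monomial together with a non-crossing partition. Since $W$ is independent of $X$, Lemma~\ref{lem:cactus} shows that $\varphi$ is a finite sum over terms. The value of a term is the product of its coefficient, its weight and the expectation of its $W$-factors. Say that two arcs \emph{coincide} if their end points lie in the same two blocks. As $W$ and $W'$ are centered, a term vanishes unless each arc coincides with another one.

Going around the cycle, an arc starts at a row or at a column. We call this its orientation. Coinciding nested arcs have the same orientation, and coinciding disjoint arcs have opposite orientations. Otherwise their four end points would form a crossing.

\emph{Step 2: Gaps.} Let $e$ and $e'$ be coinciding arcs. Suppose that either $e'$ is a descendant of $e$, or $e$ is the first letter of the word and $e'$ is disjoint from it. Define two paths $I$ and $J$, possibly of length zero. In the first case they are the two parts of $e$ outside $e'$. In the second they are the two parts of the cycle between $e$ and $e'$.

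Both ends of $I$ lie in one block, and both ends of $J$ lie in a different block. Since the partition is non-crossing, any other block that meets $I$ lies in the interior of $I$, and likewise for $J$. In particular, no block meets both.

Call an arc \emph{intermediate} if it is a proper ancestor of $e'$ and is neither $e$ nor an ancestor of $e$. Such an arc has one end in $I$ and one in $J$. By the forest structure, an arc with an end in the interior of $I$ is contained in $I$ or is intermediate. The same holds for $J$. We draw two conclusions.
\begin{itemize}
\item[(a)] In a non-vanishing term, each intermediate arc coincides with $e'$ or with another intermediate arc. To see this, suppose it does not coincide with $e'$. Then one of its ends lies in a block interior to, say, $I$. An arc coinciding with it has one end in this block and the other in a block that meets $J$. That arc is not contained in $I$, so it is intermediate.
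\item[(b)] If there are no intermediate arcs, the term factors into three: one for $I$ closed to a cycle, one for $J$ closed to a cycle, and one for the cycle with $I$ and $J$ contracted. The three non-crossing partitions can be chosen freely, and their weights multiply by Lemma~\ref{lem:cactus}. An arc inside $I$ has an end in an interior block, so it can only coincide with arcs inside $I$. The same holds for $J$. Hence the expectations of the $W$-factors also multiply.
\end{itemize}

\emph{Step 3: Nested coincidences cancel.} Call a term \emph{bad} if some arc coincides with one of its children. Let $e$ be the first such arc in depth-first order, with parents before children. The child $e'$ is unique, since two such children would be disjoint and have the same orientation.

Group the bad terms according to what remains when the gaps $I$ and $J$ of $e,e'$ are contracted. Changing the contents of the gaps does not affect coincidences outside them, so it does not affect the choice of $e$. Within one group we therefore sum over all words $AZ_sB$ of the relevant $\Delta_{s+1}$ with a marked letter $Z_s$, and over all terms of $A$ and of $B$. By (b), the sum contains the factor \eqref{eq:cancel}. Thus the bad terms add up to zero, and $\varphi$ can be computed from the other terms, which we call \emph{good}.

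A good non-vanishing term has no nested coinciding arcs at all. Otherwise take such a pair with the fewest intermediate arcs. By (a) it has none, so it consists of a parent and a child.

\emph{Step 4: Proof of \eqref{eq:sd}.} Consider a good non-vanishing term of $Z'M$, and let $e$ be the arc of $Z'$. Coinciding arcs are now disjoint and of opposite orientations, so $e$ coincides with exactly one arc $e'$. By (a) there are no intermediate arcs. Hence $e'$ is a letter of $M$, and $M=AZ_s^TB$. By (b), the good terms in which $e$ coincides with this letter are the products of good terms of $Z'Z_s^T$, $A$ and $B$. Applying Step 3 to each of these three words proves \eqref{eq:sd}.

\emph{Step 5: Conclusion.} First take $W'_{ij}=W_{ij}^2-v$, and sum \eqref{eq:sd} over the words $M$ of $\Delta_t^T$. The right hand side vanishes, by \eqref{eq:cancel} if $t\ge1$ and trivially if $t=0$. This says that $\varphi(Z_tZ_t^T)=v\varphi(\Delta_t\Delta_t^T)=\tilde\tau_t^2$. Next take $W'=W$ and $s=t$, which gives
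\begin{equation}\label{eq:sd2}
\varphi(Z_tM)=\tilde\tau_t^2\sum_{M=AZ_t^TB}\varphi(A)\varphi(B).
\end{equation}
The trace is invariant under cyclic shifts and transposition. Hence \eqref{eq:sd2} determines $\varphi$ on all words in $X$ and $Z_t$ from its values on words in $X$. Gaussian integration by parts and concentration of normalized traces give the same recursion for $\tilde\tau_tG$ in place of $Z_t$. This proves the claim about moments. Finally, \eqref{eq:sd2} and the computation following \eqref{eq:cancel} give $\varphi(Z_tq_t(X+Z_t)^T)=\tilde\tau_t^2\alpha(\nu^{\tilde\tau_t},q_t)=\tilde\tau_t^2$. Expanding $\varphi(\Delta_{t+1}\Delta_{t+1}^T)$ yields \eqref{eq:sepoly}.
\end{proof}

\subsection{Approximate completion}
We now return to the iteration \eqref{eq:stage1}.

\begin{theorem}\label{thm:approx}
For every $\xi>0$ there are $w$ and $T$, depending only on $p,\eps,\kappa,\xi$, such that
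\[
\limsup_{N\to\infty}\E\|X_T-X\|_F^2/n\le\xi^2 .
\]
\end{theorem}
\begin{proof}
Put $C_1=v/((1-\rho_1)(1-\theta))$ and $C_2=v\kappa^2+C_1+1$. By \eqref{eq:theta} we can choose $T$ and $\tau_*\in(0,1]$ with $\theta^Tv\kappa^2+C_1\tau_*^2\le v\xi^2$. Let $w=\min(w_0\tau_*,(1-\rho_1)/(2C_2))$. We prove two statements by induction on $t$.
\begin{itemize}
\item[(i)] For each $\eta>0$ some admissible iteration has $\limsup\E\|X_t-X-\Delta_t\|_F^2/n\le\eta^2$.
\item[(ii)] The limit $\tau_t^2=v\lim\E\|X_t-X\|_F^2/n$, which exists by (i), is at most $\theta^tv\kappa^2+C_1\tau_*^2$.
\end{itemize}
Both are clear for $t=0$. Assume that they hold for $t$. As $\eta\to0$ we have $\tilde\tau_t\to\tau_t$, and
\begin{equation}\label{eq:close}
\limsup\E\|Y_t-(X+Z_t)\|_F^2/n\le C\eta^2,
\end{equation}
because $W$ has bounded entries. Lemma~\ref{lem:poly} and \eqref{eq:lip} show that $\E\nu_{Y_t}\to\nu:=\nu^{\tau_t}$. By Lemma~\ref{lem:conc}, $\nu_{Y_t}\to\nu$ weakly in probability.

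Apply Corollary~\ref{cor:gain} with $s=\max(\tau_t,\tau_*)$. Since $s^2\le C_2$, we get $\alpha(\nu,f_\nu)\ge w$. Put $g=f_\nu/\alpha(\nu,f_\nu)$, so that $\alpha(\nu,g)=1$. The bounded function subtracted in \eqref{eq:D} converges uniformly to $g$ in probability, and hence
\begin{equation}\label{eq:close2}
\E\|X_{t+1}-(Y_t-g(Y_t))\|_F^2/n\to0 .
\end{equation}

Choose an odd polynomial $q$ within $\eta$ of $g$ in the $C^1$ norm on $[-\kappa-2\tilde\tau_t,\kappa+2\tilde\tau_t]$. Then $\alpha(\nu^{\tilde\tau_t},q)\to1$ as $\eta\to0$. The choice $q_t=q/\alpha(\nu^{\tilde\tau_t},q)$ extends the admissible iteration by one step. By Lemma~\ref{lem:poly},
\[
\E\|(g-q_t)(X+Z_t)\|_F^2/n\to\int(g-q_t)^2\,d\nu^{\tilde\tau_t},
\]
and the right hand side tends to zero with $\eta$. Together with \eqref{eq:lip}, \eqref{eq:close} and \eqref{eq:close2}, this proves (i) for $t+1$. Letting $\eta\to0$ in \eqref{eq:sepoly} and using Corollary~\ref{cor:gain}, we obtain
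\[
\tau_{t+1}^2=v\Big(\int g^2d\nu-\tau_t^2\Big)\le v\Big(\frac{\tau_t^2+\tau_*^2}{1-\rho_1}-\tau_t^2\Big)=\theta\tau_t^2+(1-\theta)C_1\tau_*^2 .
\]
This proves (ii) for $t+1$. The theorem is (ii) for $t=T$.
\end{proof}

\section{Exact Completion}\label{sec:exact}
Theorem~\ref{thm:approx} still allows a small fraction of the singular vectors to be completely wrong. We remove such errors with the data that was set aside. Let
\begin{equation}\label{eq:stage2}
M_0=X_T+\frac1{p_2}P_{\Omega_2}(X-X_T).
\end{equation}

\begin{lemma}\label{lem:op}
For every $\xi_0>0$ there are $w$ and $T$, depending only on $p,\eps,\kappa,\xi_0$, such that $\|M_0-X\|\le\xi_0$ with high probability.
\end{lemma}
\begin{proof}
Take $w$ and $T$ from Theorem~\ref{thm:approx}. The law of $X_T-X$ is invariant under permutations of rows and of columns. Each row and each column therefore has expected squared norm at most $\xi^2+o(1)$. By Lemma~\ref{lem:conc} and a union bound, with high probability all rows and columns have norm at most $2\xi$, and $\|X_T-X\|_{\max}\le N^{-1/3}$.

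Condition on $X$ and $u$. The entries of $M_0-X$ are then independent and centered. They are bounded by $N^{-1/3}/p_2$ and have variances at most $(X_T-X)_{ij}^2/p_2$. By (I3), $\|M_0-X\|\le C\xi/\sqrt{p_2}$ with high probability, where $C$ is absolute. It remains to choose $\xi$ small.
\end{proof}

\subsection{The tangent space without a RIP}\label{sec:tangent}
Let $\Pi_U$ and $\Pi_V$ be the projections onto the column and row spaces of $X$. The projection onto the tangent space of the rank $r$ matrices at $X$ is
\[
PH=H-(I-\Pi_U)H(I-\Pi_V).
\]
We need every tangent vector to have a fixed share of its norm on $\Omega$. We first show that the tangent vectors nearly missed by $\Omega_1$ correspond to a subspace that is spread over many entries. The set $\Omega_2$ then detects all of them.

\begin{lemma}\label{lem:entries}
Let $R$ be a fixed square matrix of size at most $N^2$, with $\|R\|\le1$ and $\|R\|_{\max}\le N^{-1/4}$. Let $\Lambda$ be diagonal with independent centered entries, each ranging in an interval of length one. Put $R_j=R(\Lambda R)^{j-1}$. If $l=O(\log\log N)$, then with high probability $\|R_j\|_{\max}\le N^{-1/5}$ for all $j\le l$.
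\end{lemma}
\begin{proof}
Note that $\|R_j\|\le1$. Put $m_j=\max_{i\le j}\|R_i\|_{\max}$, and let $R_j^{(b)}$ be the result of resampling $\Lambda_{bb}$. Expanding in this rank one change writes $(R_j^{(b)}-R_j)_{ac}$ as a sum of at most $2^j$ products. Each has the form $(R_i)_{ab}(R_{i'})_{bc}$, with $i,i'<j$, times factors of modulus at most one. For fixed $c$ and all $a$ we thus have
\begin{equation}\label{eq:infl}
|(R_j^{(b)}-R_j)_{ac}|\le\gamma_b:=2^jm_{j-1}\max_{i<j}|(R_i)_{bc}|,\qquad\sum_b\gamma_b^2\le j4^jm_{j-1}^2 .
\end{equation}
The same bound holds with $R_{j-1}$ on the left. Since $R_{j-1}^{(b)}$ is independent of $\Lambda_{bb}$, for $j\ge2$ we get
\[
|\E(R_j)_{ac}|=\Big|\sum_bR_{ab}\,\E\big[\Lambda_{bb}(R_{j-1}-R_{j-1}^{(b)})_{bc}\big]\Big|\le\E\Big(\sum_b\gamma_b^2\Big)^{1/2}.
\]
The fluctuations are bounded by (I2) and \eqref{eq:infl}. We take $q=\log N$, so that the maximum over at most $N^4$ entries costs a factor $e^4$ in $L^q$. This gives $\|m_j\|_{L^q}\le C\sqrt q\,4^j\|m_{j-1}\|_{L^q}$. Hence $\|m_l\|_{L^q}\le N^{-1/4+o(1)}$, and Markov's inequality finishes the proof.
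\end{proof}

\begin{lemma}\label{lem:tangent}
With high probability $\|(I-P_\Omega)P\|\le1-\eps^3/64$.
\end{lemma}
\begin{proof}
Regard operators on matrices as $nN\times nN$ matrices. Put
\[
Q=I-P_{\Omega_1},\qquad R=P-\rho I,\qquad\Lambda=Q-(1-p_1)I .
\]
By concentration on the orthogonal group, the entries of $\Pi_U-\frac rnI$ and $\Pi_V-\frac rNI$ are at most $N^{-1/3}$ with high probability. As $1-\rho=(1-r/n)(1-r/N)$, we then have $\|R\|_{\max}\le N^{-1/4}$. We condition on such an $X$.

Since $P$ and $Q$ are projections, $R^2$ is a combination of $I$ and $R$, and $\Lambda^2$ is a combination of $I$ and $\Lambda$. Therefore
\begin{equation}\label{eq:expand}
(QPQ)^l=c_0I+c_1\Lambda+\text{(alternating products of $R$ and $\Lambda$ containing $R$)},
\end{equation}
with coefficients whose absolute values sum to at most $C^l$.

The same identity holds for two freely independent projections with normalized traces $\rho$ and $1-p_1$. For these, since $\rho<p_1$, the norm of $QPQ$ is at most
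\[
\Big(\sqrt{\rho p_1}+\sqrt{(1-\rho)(1-p_1)}\Big)^2\le1-(p_1-\rho)^2\le1-\eps^2/2,
\]
see \cite[Section~3.6]{vdn}. By freeness the last group of terms in \eqref{eq:expand} has trace zero, also after multiplication by $\Lambda$. Taking these two traces gives $|c_0|+|c_1|\le C(1-\eps^2/2)^l$.

Return to the actual $P$ and $Q$, and let $S$ be the spectral projection of $QPQ$ onto the eigenvalues above $1-\eps^2/4$. For $l=O(\log\log N)$, Lemma~\ref{lem:entries} and \eqref{eq:expand} show that with high probability
\[
\max_aS_{aa}\le(1-\eps^2/4)^{-l}\big(C(1-\eps^2/2)^l+C^lN^{-1/5}\big).
\]
If $l$ is a large enough multiple of $\log\log N$, this is at most $(\log N)^{-2}$.

The set $\Omega_2$ is independent of $S$, and $SP_{\Omega_2}S$ is a sum of independent positive matrices of norm at most $\max_aS_{aa}$. By (I4), applied on the range of $S$, we have $SP_{\Omega_2}S\succeq\frac{p_2}2S$ with high probability. Equivalently, $\|S(I-P_{\Omega_2})\|^2\le1-p_2/2$. If $H$ vanishes on $\Omega$ and $\|H\|_F=1$, it follows that
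\[
\|PH\|_F^2=\langle H,QPQH\rangle\le1-\frac{\eps^2}4\big(1-\|SH\|_F^2\big)\le1-\frac{\eps^2p_2}8\le1-\frac{\eps^3}{32}.
\]
Taking square roots and adjoints proves the lemma.
\end{proof}

\subsection{Optimization method}
We set $\sqrt\mu=1/(2\kappa)$ and let $\HT$ set the singular values below $\sqrt\mu$ to zero. This is the proximal map of the penalty \eqref{eq:rmu}, see \cite{olsson}.

\begin{lemma}\label{lem:ht}
If $\|H\|\le1/(4\kappa)$, then $\|\HT(X+H)-X-PH\|_F\le4\kappa\|H\|\,\|H\|_F$.
\end{lemma}
\begin{proof}
Let $M=X+H$, $A=(z-\widehat X)^{-1}$ and $B=(z-\widehat M)^{-1}$, with hats as in Section~\ref{sec:reg}. On the circle $|z|=\sqrt\mu$ we have $\|A\|\le2\kappa$ and $\|B\|\le4\kappa$. The symmetric matrix associated with $M-\HT(M)$ is $\frac1{2\pi i}\oint zB\,dz$. Insert
\[
B=A+A\widehat HA+A\widehat HA\widehat HB .
\]
The first term integrates to zero. The second gives the compression of $\widehat H$ to the kernel of $\widehat X$, which corresponds to $H-PH$. The third contributes at most $\mu(2\kappa)^2(4\kappa)\|H\|\|\widehat H\|_F=4\kappa\|H\|\|\widehat H\|_F$ in Frobenius norm.
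\end{proof}

Let $\xi_0=\eps^3/(1024\kappa)$ and $\mathcal B=\{M:\|M-M_0\|\le\xi_0\}$. The Frobenius projection $\Pi_{\mathcal B}$ onto this convex set clips the singular values of $M-M_0$ at $\xi_0$. The complete method consists of $T$ steps of \eqref{eq:stage1}, the correction \eqref{eq:stage2}, and then
\begin{equation}\label{eq:stage3}
M_{j+1}=\Pi_{\mathcal B}\big(P_\Omega X+(I-P_\Omega)\HT(M_j)\big).
\end{equation}
It uses only the observed entries and the constants $p$, $\eps$ and $\kappa$. We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $0<\eps<p<1$ and $\kappa\ge1$. There are $w$ and $T$, depending only on these numbers, with the following property. Let $\eps N\le n\le N$, and let $X$ be an $n\times N$ matrix of rank $r$ with independent Haar distributed left and right singular vectors and non-zero singular values in $[1/\kappa,\kappa]$. Suppose that each entry is observed independently with probability $p$, and that
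\[
r(n+N-r)\le(p-\eps)\,nN .
\]
Then, with probability tending to one as $N\to\infty$, uniformly in $n$, $r$ and the singular values,
\[
\|M_j-X\|_F\le\sqrt n\,(1-\eps^3/128)^j\qquad\text{for all }j\ge0 .
\]
In particular, accuracy $\zeta\in(0,1)$ is reached after $T+O(\eps^{-3}\log(N/\zeta))$ singular value decompositions.
\end{theorem}
\begin{proof}
We work on the events of Lemmas~\ref{lem:op} and~\ref{lem:tangent}. Then $X\in\mathcal B$, so $H=M_j-X$ has $\|H\|\le2\xi_0$, and $\Pi_{\mathcal B}$ does not increase the distance to $X$. By Lemma~\ref{lem:ht},
\[
\|M_{j+1}-X\|_F\le\|(I-P_\Omega)(\HT(M_j)-X)\|_F\le\Big(1-\frac{\eps^3}{64}+8\kappa\xi_0\Big)\|H\|_F=\Big(1-\frac{\eps^3}{128}\Big)\|H\|_F .
\]
Finally, $\|M_0-X\|_F\le\sqrt n\,\xi_0\le\sqrt n$.
\end{proof}

The theorem covers the common test case $X=AB^T/\sqrt{nN}$ with standard Gaussian factors of width $r$. Its singular vectors are Haar distributed. Since $r/n\le\rho<p$, its non-zero singular values lie in a fixed interval $[1/\kappa,\kappa]$ with high probability.

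The proof also gives a missing data counterpart of the separation result in \cite{olsson}. A stationary point $M_s$ of $r_\mu(\sigma(M))+\|P_\Omega(M-X)\|_F^2$ is obtained by thresholding $Z=P_\Omega X+(I-P_\Omega)M_s$. If $Z\in\mathcal B$, then $Z$ is a fixed point of \eqref{eq:stage3}, and the contraction above forces $M_s=Z=X$. Thus $X$ is the only stationary point whose matrix $Z$ lies in the computable set $\mathcal B$.

\paragraph{An example below the threshold.}
We end this section by showing that the count in Theorem~\ref{thm:main} cannot be improved. Let $\kappa>1$ and draw the non-zero singular values independently and uniformly from $[1/\kappa,\kappa]$. Then $X$ has a density on the $d$-dimensional manifold of rank $r$ matrices. If $d\ge(p+\eps)nN$, then $|\Omega|<d$ with high probability.

Fix such an $\Omega$. The restriction of $P_\Omega$ to the manifold is analytic, so outside a null set it has locally constant rank, which is less than $d$. In suitable local coordinates it therefore forgets at least one coordinate. By Fubini's theorem, every measurable set on which it is injective is a null set. The set of matrices that a given estimator recovers is of this kind. Hence any estimator, whatever its running time, succeeds with probability tending to zero.

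\section{Conclusions}
We have shown that non-convex regularization completes a random low rank matrix exactly, and in polynomial time, once the observed entries outnumber the degrees of freedom by an arbitrarily small fixed factor. In this model there is no first order gap between what is identifiable and what can be computed. No RIP and no prior initial solution are needed.

The result assumes a fixed sampling rate, so it is sharp for ranks proportional to the dimension. It also assumes random singular vectors and a bounded condition number. The proof gives no explicit bound on how large $N$ must be, and we have not tested the method numerically. Reaching the same limit for $r=o(N)$, or for deterministic incoherent matrices, is not addressed here.

\end{document}
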